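\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Lc}{\Lambda_{\mathrm{con}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\title{Branching Brownian motion on symmetric spaces:\\ limit sets and limit measures in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

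\begin{document}
\maketitle

\begin{abstract}
We describe the boundary behaviour of branching Brownian motion on symmetric spaces of noncompact type. In the hyperbolic plane, Lalley and Sellke showed that the limit set fills the boundary exactly when the process survives locally. This fails in every space of higher rank. Each simple root has its own critical branching rate, past which the limit set is a union of fibres of the corresponding flag fibration. There is a phase in which the process leaves every compact set and still accumulates at every point at infinity. We compute the Hausdorff dimension of the limit set, apart from spaces with a factor $Sp(p,p+1)$ or $F_{4(-20)}$, where we give bounds. For all spaces, all flag manifolds and all branching rates, we show that the conical limit set has the affinity dimension and the empirical limit measure has the Lyapunov dimension, and we decide when this measure has a density. Finally, we compute the dimension of the limit measure of a branching random walk on a hyperbolic group. This disproves and corrects a conjecture of Geldbach.
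\end{abstract}

\section{Introduction}

A population of particles escaping to infinity leaves two traces on the boundary of the space. One is the set $\Lambda$ of points at which it accumulates. The other is the limit $\mu_\infty$ of its empirical distribution. A single unusual line of descent is enough to contribute to $\Lambda$, whereas $\mu_\infty$ only sees the majority. One wants to know how large these objects are, and at which branching rates they change character.

For branching Brownian motion (BBM) with rate $\beta$ in the hyperbolic plane, the answers are known. Lalley and Sellke \cite{LS} proved that $\dim\Lambda=\frac12(1-\sqrt{1-8\beta})$ for $\beta\le1/8$, and that $\Lambda$ is the whole circle for $\beta>1/8$. The value $1/8$ is also the threshold for local survival. Their theorem has analogues for real hyperbolic spaces \cite{KPS}, trees \cite{HL}, hyperbolic groups \cite{SWX} and relatively hyperbolic groups \cite{DWY}. The measure $\mu_\infty$ was constructed in \cite{CH,KW,Woess}. Geldbach \cite{Gel} showed that in the hyperbolic plane it has dimension $2\beta\wedge1$, and that it has a density when $\beta>1/2$.

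All these dimension results concern spaces with some form of negative curvature. We treat symmetric spaces of arbitrary rank, such as $SL_n(\RR)/SO(n)$, for which we know of no earlier result of this kind. Two things change. The part of the boundary seen from a distant particle is a box with sides of different exponential orders, so the geometry is self-affine. Moreover, a line of descent can undo its progress in one root direction while it escapes in the others. As a result, the single transition of Lalley and Sellke splits into several.

\subsection{The model}

Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, and let $K$ be a maximal compact subgroup. Give $X=G/K$ a $G$-invariant Riemannian metric, and put $o=K$. We refer to \cite{GJT,Knapp} for the structure theory used below.

Let $\fa$ be a Cartan subspace, $\Sigma^+$ the set of positive restricted roots, $m_\gamma$ their multiplicities and $\Pi$ the set of simple roots. We identify $\fa$ with its dual and put $\rho=\frac12\sum_{\gamma\in\Sigma^+}m_\gamma\gamma$. The closed Weyl chamber is $\fa^+$ and its interior is $\fa^{++}$. Each $z\in X$ can be written as $ke^{\kappa(z)}o$ with $k\in K$ and a unique $\kappa(z)\in\fa^+$. The map $\kappa$ is $1$-Lipschitz.

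Let $P$ be the minimal parabolic subgroup associated with $\Sigma^+$, and let $F=G/P$ be the Furstenberg boundary. For $I\subseteq\Pi$, let $P_I\supseteq P$ be the parabolic subgroup whose Levi factor $L_I$ has simple roots $I$. We write $\pi_I:F\to F_I=G/P_I$ for the projection, so that $F_\emptyset=F$. The flag manifolds $F_I$ carry $K$-invariant Riemannian metrics, and $\dim$ denotes Hausdorff dimension. A measure \emph{has dimension $s$} if it is carried by a set of dimension $s$ and gives no mass to Borel sets of smaller dimension.

Let $\omega$ be the $K$-invariant probability measure on $F$. The harmonic measure of $z=go$ is $\omega_z=g\omega$. The closure of $\{\omega_z:z\in X\}$ is the Furstenberg compactification of $X$, and $z_j\to\xi\in F$ means that $\omega_{z_j}\to\delta_\xi$ weakly.

BBM starts with one particle at $o$. Particles follow independent diffusions with generator $\frac12\Delta$ and split into two at rate $\beta>0$. We write $\cN(t)$ for the population at time $t$, $Z_u(t)$ for the positions and $(\cF_t)$ for the natural filtration. The process eventually leaves every compact set if and only if
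\[
\beta\le\beta_c:=|\rho|^2/2,
\]
which is the bottom of the spectrum of $-\frac12\Delta$. We study three objects.
\begin{itemize}
\item The \emph{limit set} $\Lambda\subseteq F$ consists of the limits of sequences of particle positions. It is closed.
\item The \emph{conical limit set} $\Lc$ consists of the flags $kP$, $k\in K$, for which some unbounded sequence of particle positions stays at bounded distance from the chamber $k\exp(\fa^+)o$.
\item The \emph{empirical limit measure} $\mu_\infty$ is the weak limit of $|\cN(t)|^{-1}\sum_{u\in\cN(t)}\delta_{Z_u(t)}$.
\end{itemize}
We will see that $\mu_\infty$ exists, that $\mu_\infty(\Lc)=1$ and that $\Lc\subseteq\Lambda$, almost surely.

\subsection{Results}

For a simple root $\alpha$ define
\[
\beta_\alpha=\frac{\langle\rho,\alpha\rangle^2}{2|\alpha|^2},
\qquad
\delta_\alpha(\beta)=\frac{\langle\rho,\alpha\rangle-\sqrt{\langle\rho,\alpha\rangle^2-2\beta|\alpha|^2}}{|\alpha|^2}
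\quad(\beta\le\beta_\alpha).
\]
In rank one, $\beta_\alpha=\beta_c$. In higher rank $\rho$ is not proportional to a simple root, so $\beta_\alpha<\beta_c$ for every $\alpha$.

\begin{thm}\label{thm:limit}
Let $I=\{\alpha\in\Pi:\beta>\beta_\alpha\}$. Almost surely $\Lambda=\supp\mu_\infty$, and the following hold.
\begin{enumerate}
\item[(i)] $\Lambda$ is a union of fibres of $\pi_I$. In particular, $\Lambda=F$ if $I=\Pi$.
\item[(ii)] If $I\ne\Pi$, then
\begin{equation}\label{eq:dimLambda}
\dim\Lambda\ \le\ \dim(P_I/P)+\max_{\alpha\notin I}\delta_\alpha(\beta)\ <\ \dim F .
\end{equation}
\item[(iii)] The first inequality in \eqref{eq:dimLambda} is an equality if $G$ has no factor locally isomorphic to $Sp(p,p+1)$ or $F_{4(-20)}$.
\end{enumerate}
\end{thm}

For the groups excluded in (iii), we only obtain the lower bound with $\delta_\alpha\wedge m_\alpha$ in place of $\delta_\alpha$.

The remaining results are stated in terms of velocities. Put
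\[
\theta(v)=\beta-\tfrac12|v-\rho|^2,\qquad \cV=\{v\in\fa^{++}:\theta(v)>0\}.
\]
A single particle has velocity $\rho$, and $\theta(v)$ is the growth rate of the number of particles with velocity $v$. For $k\in K$ and a unit vector $v\in\fa^+$, let $kv(\infty)$ be the endpoint of the geodesic ray $t\mapsto ke^{tv}o$ on the sphere at infinity of $X$.

\begin{thm}\label{thm:sphere}
Let $\mathcal C$ be the closure of $\{v/|v|:v\in\cV\}$. Almost surely, the set of accumulation points of the particles on the sphere at infinity is
$\{kv(\infty):kP\in\Lambda,\ v\in\mathcal C\}$.
\end{thm}

Since $\rho$ is positive on $\fa^+\setminus\{0\}$, the set $\mathcal C$ contains all unit vectors of $\fa^+$ once $\beta$ is close enough to $\beta_c$. So in every space of rank at least two, there is an interval of branching rates for which the process leaves every compact set and accumulates at every point at infinity.

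Now fix any $I\subsetneq\Pi$, and let $d=\dim F_I$. Let $\Sigma_I$ be the set of positive roots outside the span of $I$. For $v\in\fa^+$, list the numbers $\gamma(v)$, $\gamma\in\Sigma_I$, with multiplicities $m_\gamma$, as $\chi_1(v)\le\dots\le\chi_d(v)$. Following Falconer \cite{Fal}, set
\[
\varphi_s(v)=\int_0^s\chi_{\lceil x\rceil}(v)\,dx\qquad(0\le s\le d).
\]
The \emph{Lyapunov dimension} of $v\in\cV$ is
\begin{equation}\label{eq:D}
D_I(v)=\max\{s\in[0,d]:\varphi_s(v)\le\theta(v)\}
=\min_{\tau\ge0}\Big(\tau\theta(v)+\sum_{i=1}^d\big(1-\tau\chi_i(v)\big)_+\Big).
\end{equation}
The minimum is attained at $\tau=0$ if $D_I(v)=d$, and at $\tau=1/\chi_{\lfloor D_I(v)\rfloor+1}(v)$ otherwise. In Section \ref{sec:typical} we construct, for each $v\in\cV$, a probability measure $\mu^v$ on $F$ which records the limits of the particles with velocity $v$. For $v=\rho$ it is $\mu_\infty$.

\begin{thm}\label{thm:measure}
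Let $v\in\cV$ and $I\subsetneq\Pi$. Almost surely, $\pi_I\mu^v$ has dimension $D_I(v)$. It is absolutely continuous if $\theta(v)>\varphi_d(v)$, and singular otherwise. In particular,
\[
\dim\mu_\infty=\min_{\tau\ge0}\Big(\beta\tau+\sum_{\gamma\in\Sigma^+}m_\gamma\big(1-\tau\langle\gamma,\rho\rangle\big)_+\Big),
\]
and $\mu_\infty$ has a density if and only if $\beta>2|\rho|^2=4\beta_c$.
\end{thm}

In the hyperbolic plane this contains the dimension and density results of \cite{Gel}. It also gives singularity at $\beta=1/2$, which is Question 5.1 there. Measures built from particles of other speeds are proposed in Question 5.2 of that paper.

\begin{thm}\label{thm:conical}
For every $\beta>0$ and $I\subsetneq\Pi$, almost surely
\[
\dim\pi_I(\Lc)=\sup_{v\in\cV}D_I(v).
\]
\end{thm}

The right-hand side is the analogue of Falconer's affinity dimension. For Kleinian groups, the dimension of the conical limit set is given by the theorem of Bishop and Jones \cite{BJ}. For discrete groups in higher rank the corresponding problem is much harder; see \cite{PSW,LPX} for Anosov groups. That randomness helps with self-affine lower bounds is familiar from \cite{JPS}. Theorem \ref{thm:sphere} parallels Benoist's description of the limit set of a Zariski dense group \cite{Ben}.

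As an example, take $G=SL_n(\RR)$, scaled so that the roots have length one. For $n=2$ this is the hyperbolic plane. Here $\beta_\alpha=1/8$ for all $\alpha$, while $\beta_c=n(n^2-1)/48$. For every $n$, the limit set has the Lalley--Sellke dimension $\frac12(1-\sqrt{1-8\beta})$ up to $\beta=1/8$. Its dimension then jumps from $\frac12$ to $n(n-1)/2$. For $n=3$ the formulas give $\dim\mu_\infty=\min\{2\beta,1+\beta,3\}$ and the following table.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc}
 &0<\beta\le1/8&1/8<\beta\le1/2&\beta>1/2\\ \hline
\text{local survival}&\text{no}&\text{no}&\text{yes}\\
\dim\Lambda&\frac12(1-\sqrt{1-8\beta})&3&3\\
\dim\Lc&\frac12(1-\sqrt{1-8\beta})&2-2\sqrt{(1-2\beta)/3}&3
\end{array}
\]

Our last result concerns the discrete setting. Let $\Gamma$ be a non-elementary hyperbolic group with a word metric, and give $\partial\Gamma$ a visual metric with parameter $a>1$. Let $\nu$ be a finitely supported probability measure whose support generates $\Gamma$ as a semigroup. Let $\ell$ be its drift and $h$ its asymptotic entropy. Consider the branching random walk in which each child makes an independent $\nu$-step from its parent. We assume that the offspring law is supported on $\{1,2,\dots\}$ and has mean $e^\beta>1$ and finite variance.

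\begin{thm}\label{thm:group}
Almost surely, the empirical limit measure on $\partial\Gamma$ has dimension $\dfrac{\beta\wedge h}{\ell\log a}$.
\end{thm}

Geldbach \cite[Question 5.4]{Gel} conjectured the value $\frac{\beta}{\ell\log a}\wedge\dim\partial\Gamma$. This is correct for $\beta\le h$. If $\Gamma$ is not virtually free, then $h/(\ell\log a)<\dim\partial\Gamma$ by \cite{GMM}, so the conjecture fails for every $\nu$ and every $\beta>h$. The quantity $\beta\wedge h$ was found by Brieussel, Kaiser, Kl\"otzer and Sava-Huss \cite{BKKS} as the entropy growth rate of the empirical distributions.

Section \ref{sec:typical} describes the particles with a given velocity. Section \ref{sec:measure} proves Theorem \ref{thm:measure} by a second moment estimate restricted to typical particles, an idea we take from \cite{Gel}. Section \ref{sec:conical} proves Theorem \ref{thm:conical}. Section \ref{sec:limit} proves Theorems \ref{thm:limit} and \ref{thm:sphere}. There, particles whose velocity lies just outside the Weyl chamber fill the fibres, and the remaining directions are controlled by finitely many BBMs on the real line. Section \ref{sec:group} treats hyperbolic groups, and Section \ref{sec:open} lists some questions.

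\section{Typical particles}\label{sec:typical}

Constants $c,C>0$ may change from line to line. Let $\fn=\bigoplus_{\gamma\in\Sigma^+}\fg_{-\gamma}$, $N=\exp\fn$ and $A=\exp\fa$. We use an $\Ad(K)$-invariant inner product on $\fg$ coming from the Cartan involution, and write $|n|=|\log n|$. Each $z\in X$ is uniquely of the form $ne^{H(z)}o$ with $n\in N$ and $H(z)\in\fa$. We have
\begin{equation}\label{eq:sizes}
|H|\le d(o,ne^Ho),\qquad |n|\le e^{C(1+d(o,ne^Ho))},\qquad d(o,no)\le C\log(2+|n|).
\end{equation}
The left-invariant Riemannian distance on $N$ satisfies $d_N(e,n)\le|n|\le C(1+d_N(e,n))^C$.

For $I\subsetneq\Pi$ let $\fn_I=\bigoplus_{\gamma\in\Sigma_I}\fg_{-\gamma}$, $N_I=\exp\fn_I$ and $N^I=N\cap L_I$. Then $N=N_I\rtimes N^I$, and $L_I$ normalises $N_I$. The map $Y\mapsto\exp(Y)P_I$ identifies $\fn_I$ with an open subset of $F_I$ of full measure, which we call \emph{the chart}. On the chart, $N$ acts by polynomial volume-preserving maps, and $l\in L_I$ acts by $\Ad(l)$. In particular, $e^H$ acts diagonally with eigenvalues $e^{-\gamma(H)}$, $\gamma\in\Sigma_I$.

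Write a single Brownian motion as $Z_t=g_to$ with $g_t=n_te^{H_t}$. The increments $g_s^{-1}g_t$ are stationary and independent, and $H_t$ is a standard Brownian motion in $\fa$ with drift $\rho$; see \cite{Bab}. The maximal displacement during a unit of time has a Gaussian tail.

We use the heat kernel estimate of Anker, Ji and Ostellari \cite{AJ,AO}. For $H\in\fa^+$ and $t>0$,
\[
p_t(o,e^Ho)\asymp t^{-\dim X/2}\prod_{\gamma}(1+\gamma(H))(1+t+\gamma(H))^{\frac{m_\gamma+m_{2\gamma}}2-1}\;
e^{-|\rho|^2t/2-\langle\rho,H\rangle-|H|^2/2t},
\]
where the product is over the indivisible positive roots. The volume density in polar coordinates is at most $Ce^{2\langle\rho,H\rangle}$. So for $t\ge1$ and any $\alpha\in\Pi$, the density of $\kappa(Z_t)$ at $H$ is at most
\begin{equation}\label{eq:heat}
C\,t^{-\dim\fa/2}\Big(1+\frac{|H|}t\Big)^C\,\frac{1+\alpha(H)}t\,\exp\Big(-\frac{|H-t\rho|^2}{2t}\Big).
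\end{equation}

For $v\in\fa$ put
\[
w(t)=\exp\big(\langle v-\rho,H_t-tv\rangle-\theta(v)t\big).
\]
Then $e^{\beta t}w(t)$ is the Girsanov martingale that changes the drift of $H_t$ to $v$. Let $\PP_v$ be the tilted law of the path. Under $\PP_v$ the increments of $g_t$ are still stationary and independent, and the unit-time displacements still have Gaussian tails. Hence, almost surely, $H_t/t\to v$ and the displacement during $[t,t+1]$ is $o(t)$. The convergence statements in the next two lemmas are instances of Kaimanovich's theory of regular sequences \cite{Kai}.

\begin{lem}\label{lem:inside}
Let $v\in\fa^{++}$. Under $\PP_v$ the following hold.
\begin{enumerate}
\item[(i)] Almost surely $n_t$ has a limit $n_\infty$, and $Z_t\to n_\infty P$.
\item[(ii)] The element $n^{(t)}=g_t^{-1}n_\infty e^{H_t}\in N$ has the law of $n_\infty$ and is independent of the path up to time $t$. Almost surely $|n^{(t)}|\le e^{o(t)}$.
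\item[(iii)] For each $I\subsetneq\Pi$, the law of $n_\infty P_I$ has a bounded density on the chart.
\end{enumerate}
\end{lem}

\begin{proof}
An increment $n'e^{H'}$ made after time $s$ multiplies $n_s$ on the right by $e^{H_s}n'e^{-H_s}$. For an increment over at most one unit of time, this factor has size at most $e^{-cs+o(s)}$ by \eqref{eq:sizes}. So $n_t$ converges. As $e^{H_t}$ contracts the chart of $F$ to the origin, $g_t\omega\to\delta_{n_\infty P}$. This proves (i).

The element $n^{(t)}$ is the limit $n_\infty$ of the path $(g_t^{-1}g_{t+s})_{s\ge0}$. It is a product of factors of size at most $e^{-cj+o(t+j)}$, $j\ge0$. This proves (ii).

Write $g_1=xme^H$ with $x\in N_I$ and $m\in N^I$. By the heat kernel estimate, $g_1$ has a density $q(x,m,H)\le C\exp(-c\,d(o,xme^Ho)^2)$ with respect to $dx\,dm\,dH$. The Jacobian and the Girsanov factor are exponential in $H$, and have been absorbed. We have $n_\infty P_I=x\cdot(me^Hn^{(1)}P_I)$. For fixed $m$, $H$ and $n^{(1)}$, this is a right translate of $x$ in $N_I$. So its density is at most $\iint\sup_xq(x,m,H)\,dm\,dH$, which is finite by \eqref{eq:sizes}.
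\end{proof}

Let $s_\alpha$ denote the reflection in a simple root $\alpha$, and also a representative of it in $K$.

\begin{lem}\label{lem:outside}
If $v\in s_\alpha\fa^{++}$, then $\PP_v$-almost surely $Z_t$ converges to a point of $Ns_\alpha P$.
\end{lem}

\begin{proof}
Take $I=\{\alpha\}$. We have $\alpha(v)<0$, and $\gamma(v)>0$ for $\gamma\in\Sigma_I$, since $s_\alpha$ permutes $\Sigma_I$. Write $g_t=x_tl_t$ with $x_t\in N_I$ and $l_t=m_te^{H_t}\in N^IA$. The element $e^{-H_t}m_te^{H_t}$ is a product of at most $t+1$ factors $e^{H_j-H_t}m'_je^{H_t-H_j}$, with $j\le t$, $m'_j\in N^I$ and $|m_j'|\le e^{o(t)}$. Since $\alpha(v)<0$, each factor has size at most $e^{o(t)}$. By \eqref{eq:sizes}, therefore,
\[
l_t=e^{tv}c_t\qquad\text{with }d(o,c_to)=o(t).
\]
It follows that $\Ad(l_t)$ contracts $\fn_I$ exponentially. So $x_t$ has a limit $x_\infty$, as in the previous proof.

Now $g_t\omega=x_ts_\alpha e^{ts_\alpha v}(s_\alpha^{-1}c_t\omega)$. The measure in brackets has density at most $e^{o(t)}$ with respect to $\omega$. The $\omega$-measure of the complement of the ball of radius $R$ in the chart of $F$ is at most $CR^{-c}$. So the measure in brackets concentrates on the ball of radius $e^{\eps t}$, for each $\eps>0$. For small $\eps$, the element $e^{ts_\alpha v}$ shrinks this ball to the origin. Hence $Z_t\to x_\infty s_\alpha P$.
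\end{proof}

We return to the branching process. A \emph{ray} is an infinite line of descent. Fix $v\in\fa$ with $\theta(v)>0$, and let $w_u(t)$ be the weight $w(t)$ of the path of $u$. The additive martingale $\sum_{u\in\cN(t)}w_u(t)$ converges almost surely and in $L^1$ to a limit $W>0$, because $|v-\rho|^2<2\beta$ \cite{Big,Nev}. Let $M^v$ be the measure on rays that gives mass $w_u(t)W_u$ to the rays through $u\in\cN(t)$. Here $W_u$ is the copy of $W$ generated by $u$ after time $t$.

The many-to-one and many-to-two formulas \cite{HR} give, for non-negative functions $f$ of one or two paths,
\begin{align}
\EE\int f\,dM^v&=\EE_v[f],\label{eq:one}\\
\EE\iint_{u\ne u'}f(u,u')\,M^v(du)M^v(du')&=2\beta\int_0^\infty\EE_v^t[w(t)f]\,dt.\label{eq:two}
\end{align}
Under $\PP_v^t$, two paths with law $\PP_v$ coincide until time $t$ and then continue independently. Formula \eqref{eq:two} is obtained by summing over the branching event at which the two rays separate, and only uses $\EE W=1$.

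For $v\in\cV$, Lemma \ref{lem:inside} and \eqref{eq:one} show that $M^v$-almost every ray $u$ has a limit $\xi_u\in F$. We define $\mu^v$ as the image of $M^v/W$ under $u\mapsto\xi_u$.

\begin{prop}\label{prop:conv}
Let $v\in\cV$. Almost surely, $\sum_{u\in\cN(t)}w_u(t)\delta_{Z_u(t)}\to W\mu^v$ weakly, and $\mu^v(\Lc)=1$. In particular, $\mu_\infty$ exists and equals $\mu^\rho$.
\end{prop}

\begin{proof}
For $f$ continuous on the compactification,
\[
\sum_{u\in\cN(t)}w_u(t)f(Z_u(t))=\EE\Big[\int f(Z_u(t))\,M^v(du)\,\Big|\,\cF_t\Big].
\]
The integral is bounded by $\|f\|_\infty W$ and converges to $W\int f\,d\mu^v$. By dominated convergence for conditional expectations (Hunt's lemma), the left-hand side has the same limit. We apply this to a countable dense set of functions. For $v=\rho$, all weights equal $e^{-\beta t}$.

Since the law of $n^{(t)}$ does not depend on $t$, we have $\liminf|n^{(t)}|<\infty$ along the integers, $\PP_v$-almost surely. Also $d(Z_t,n_\infty e^{H_t}o)=d(o,n^{(t)}o)$, and $H_t\in\fa^+$ for large $t$. If $n_\infty P=kP$ with $k\in K$, the chambers $n_\infty\exp(\fa^+)o$ and $k\exp(\fa^+)o$ are at bounded distance. So $n_\infty P$ is a conical limit point.
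\end{proof}

\section{From typical particles to limit measures}\label{sec:measure}

In this section we prove Theorem \ref{thm:measure}. Fix $v\in\cV$ and $I\subsetneq\Pi$, and write $\theta=\theta(v)$, $\chi_i=\chi_i(v)$, $D=D_I(v)$ and $M=M^v$. Let $\zeta_u=\pi_I(\xi_u)$, viewed in the chart.

For small $\eps>0$ and for $R\ge1$, let $\cT(R,\eps)$ be the set of rays satisfying
\[
|H_t-tv|\le R+\eps t,\qquad |n_t|\le R,\qquad |n^{(t)}|\le Re^{\eps t}\qquad\text{for all }t\ge0 .
\]
By Lemma \ref{lem:inside}, these sets increase to a set of full $M$-measure as $R\to\infty$. Below, constants in exponents do not depend on $R$ or $\eps$, while prefactors may. Along a ray of $\cT(R,\eps)$ we have
\begin{equation}\label{eq:weight}
ce^{-(\theta+C\eps)t}\le w(t)\le Ce^{-(\theta-C\eps)t},\qquad |g_t^{-1}\zeta_u|\le Ce^{C\eps t}.
\end{equation}

\begin{lem}\label{lem:cover}
Almost surely, $\{\zeta_u:u\in\cT(R,\eps)\}$ has dimension at most $D+C\eps$.
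\end{lem}

\begin{proof}
We may assume $D<d$. Let $\tau>0$ attain the minimum in \eqref{eq:D}. By the many-to-one formula, the expected number of particles at time $t$ with $|H_t-tv|\le R+\eps t$ and $|n_t|\le R$ is at most $Ce^{(\theta+C\eps)t}$. For each of them, the limits of its descendants in $\cT(R,\eps)$ lie in the image under $n_t$ of a box with sides $Ce^{-t\chi_i+C\eps t}$. The maps $n_t$ are uniformly Lipschitz on bounded sets. With $r=e^{-t/\tau}$, the expected number of balls of radius $r$ needed to cover the set is thus at most
\[
Ce^{(\theta+C\eps)t}\prod_{i=1}^d\max\{1,e^{-t\chi_i}/r\}\le Cr^{-D-C\eps}.
\]
We conclude by Markov's inequality and Borel--Cantelli along integer $t$.
\end{proof}

\begin{lem}\label{lem:second}
Let $D_\eps$ be the minimum in \eqref{eq:D} with $\theta$ replaced by $\theta-C_0\eps$, for a suitable constant $C_0$. For $0<r<1$,
\[
\EE\,(M\otimes M)\{(u,u')\in\cT(R,\eps)^2:|\zeta_u-\zeta_{u'}|\le r\}\le Cr^{D_\eps}.
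\]
\end{lem}

\begin{proof}
First, $M$ has no atoms in $\cT(R,\eps)$. Indeed, an atom of mass greater than $\eta$ has an ancestor $u\in\cN(t)$ with $w_u(t)W_u>\eta$ and $W_u>c\eta e^{\theta t/2}$. The probability that such a particle exists is at most $\eta^{-1}\EE[W;\,W>c\eta e^{\theta t/2}]$, which tends to zero. So we may ignore the diagonal and use \eqref{eq:two}.

Under $\PP_v^t$, condition on the first path and suppose that it belongs to $\cT(R,\eps)$. The limit of the second path is $g_t\zeta'$, where $\zeta'$ has a bounded density by Lemma \ref{lem:inside}. On the event in the statement, $|\zeta'|\le Ce^{C\eps t}$, and $e^{H_t}\zeta'$ lies within distance $Cr$ of $n_t^{-1}\zeta_u$. The set of such $\zeta'$ has volume at most
\[
Ce^{C\eps t}\prod_{i=1}^d\min\{1,re^{t\chi_i}\}.
\]
By \eqref{eq:two} and \eqref{eq:weight}, the expectation is therefore at most
\[
C\int_0^\infty e^{-\eps t}\cdot e^{-(\theta-C_0\eps)t}\prod_{i=1}^d\min\{1,re^{t\chi_i}\}\,dt .
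\]
Substituting $t=\tau\log(1/r)$ shows that the integrand is at most $e^{-\eps t}r^{D_\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
By Lemma \ref{lem:second}, the image of $M|_{\cT(R,\eps)}$ in the chart almost surely has finite $s$-energy for every $s<D_\eps$. So it gives no mass to sets of dimension less than $D_\eps$. We let $R\to\infty$ and then $\eps\to0$, and note that $D_\eps\to D$. Together with Lemma \ref{lem:cover}, this shows that $\pi_I\mu^v$ has dimension $D$.

If $\theta>\varphi_d(v)$, then $D_\eps=d$ for small $\eps$. By Lemma \ref{lem:second} and Fatou's lemma, the image $\mu'$ of $M|_{\cT(R,\eps)}$ satisfies $\liminf_{r\to0}r^{-d}\mu'(B(\zeta,r))<\infty$ for $\mu'$-almost every $\zeta$. Hence $\mu'$ is absolutely continuous, and so is $\pi_I\mu^v$. If $\theta<\varphi_d(v)$, then $D<d$ and the measure is singular.

Suppose finally that $\theta=\varphi_d(v)=\langle\sigma,v\rangle$, where $\sigma=\sum_{\gamma\in\Sigma_I}m_\gamma\gamma$. The vector $\sigma$ is orthogonal to $I$, so $\langle\rho,\sigma\rangle=|\sigma|^2/2$. Thus $\lambda=v-\rho+\sigma$ satisfies $\langle\lambda,\sigma\rangle>0$, and in particular $\lambda\neq0$. Choose $R$ with $\PP_v(|n_\infty|\le R)>0$.

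Let $E_t$ be the union of the sets $g_u(t)\{nP_I:|n|\le R\}$ over the particles $u\in\cN(t)$ with $\langle\lambda,H_u(t)-tv\rangle\ge t^{1/3}$. Each of these sets has volume $Ce^{-\langle\sigma,H_u(t)\rangle}$. As $w(t)^{-1}e^{-\langle\sigma,H_t\rangle}=e^{-\langle\lambda,H_t-tv\rangle}$, the expected volume of $E_t$ is at most $Ce^{-t^{1/3}}$. So $\limsup E_t$, taken along the integers, is almost surely a null set.

On the other hand, the events
\[
\{\langle\lambda,H_t-tv\rangle\ge t^{1/3},\ |n^{(t)}|\le R\}
\]
have $\PP_v$-probability tending to $\frac12\PP_v(|n_\infty|\le R)$. So infinitely many of them occur with positive probability. By the Hewitt--Savage law for the unit-time increments, this probability is one. By \eqref{eq:one}, $\pi_I\mu^v$ is carried by $\limsup E_t$.
\end{proof}

\section{The conical limit set}\label{sec:conical}

Fix $I\subsetneq\Pi$, and let $s_*=\sup_{v\in\cV}D_I(v)$. Theorem \ref{thm:measure} and Proposition \ref{prop:conv}, applied along a maximising sequence, give $\dim\pi_I(\Lc)\ge s_*$. For the upper bound we may assume $s_*<d$. We cover $\pi_I(\Lc)$ by the shadows
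\[
O_R(z)=\{kP_I:k\in K,\ d(z,k\exp(\fa^+)o)\le R\}.
\]
Let $\mathcal H^s_\infty$ denote $s$-dimensional Hausdorff content.

\begin{lem}\label{lem:shadow}
For $0<s\le d$ we have $\mathcal H^s_\infty(O_R(z))\le e^{C(1+R)}e^{-\varphi_s(\kappa(z))}$.
\end{lem}

\begin{proof}
We may take $z=e^Ho$ with $H\in\fa^+$. If $d(z,ke^{H'}o)\le R$ with $H'\in\fa^+$, then $|H-H'|\le R$. So $e^{-H}ke^H$ lies in $\{g:d(o,go)\le2R\}$.

Let $\Omega$ be the unit ball of the chart, and let $U$ be a neighbourhood of the identity in $G$ with $U^{-1}UP_I\subseteq\Omega$. The set $\{g:d(o,go)\le2R\}$ is covered by $e^{C(1+R)}$ left translates of $U$. If the conjugates of $k$ and $k'$ lie in the same translate, then $k'P_I\in ke^H\Omega$. So $O_R(z)$ is covered by $e^{C(1+R)}$ isometric copies of $e^H\Omega$.

The set $e^H\Omega$ lies in a box with sides $2e^{-\chi_i(H)}$. Covering this box by balls of radius $e^{-\chi_{\lceil s\rceil}(H)}$ shows that its content is at most $Ce^{-\varphi_s(H)}$.
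\end{proof}

At the critical values of $\beta$ there is no exponential decay to spare, so the next lemma needs the polynomial factors in \eqref{eq:heat}.

\begin{lem}\label{lem:series}
If $s_*<s\le d$, then $e^{\beta t}\,\EE\big[e^{-\varphi_s(\kappa(Z_t))}\big]\le Ct^{-3/2}$ for $t\ge1$.
\end{lem}

\begin{proof}
Since $s_*<d$, we have $\theta\le\varphi_{s_*}$ on $\fa^{++}$, and by continuity on $\fa^+$. The function $\varphi_{s_*}$ is the minimum of finitely many linear forms $f_j$, one for each ordering of the roots. Each $\theta-f_j$ is non-positive on the convex set $\fa^+$ and has Hessian $-\mathrm{Id}$. If $v_j$ is its maximiser on $\fa^+$, then
\[
\theta(v)-f_j(v)\le-\tfrac12|v-v_j|^2\qquad(v\in\fa^+).
\]
Moreover, $\varphi_s\ge\varphi_{s_*}+(s-s_*)\chi_1$ and $\chi_1=\min_{\alpha\notin I}\alpha$. We also have $\beta t-|H-t\rho|^2/2t=t\theta(H/t)$. By \eqref{eq:heat}, the quantity to be estimated is at most
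\[
\frac Ct\sum_j\sum_{\alpha\notin I}\int_{\fa^+}t^{-\dim\fa/2}e^{-|H-tv_j|^2/2t}\Big(1+\frac{|H|}t\Big)^C(1+\alpha(H))\,e^{-(s-s_*)\alpha(H)}\,dH .
\]
The factor $(1+|H|/t)^C$ is absorbed by doubling the variance of the Gaussian. Integration along each level set of $\alpha$ then gives at most $Ct^{-1/2}$, and the remaining integral over $\alpha(H)\ge0$ converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conical}]
Let $s_*<s\le d$. For an integer $t$ and $u\in\cN(t+1)$, let $\Delta(u,t)$ be the maximal displacement along the path of $u$ during $[t,t+1]$. Every point of $\pi_I(\Lc)$ belongs, for some integer $R$, to the shadows $O_{R+\Delta(u,t)}(Z_u(t))$ for infinitely many pairs $(u,t)$. By the many-to-one formula, the two lemmas and the Gaussian tail of $\Delta$,
\[
\EE\sum_{t\ge1}\ \sum_{u\in\cN(t+1)}\mathcal H^s_\infty\big(O_{R+\Delta(u,t)}(Z_u(t))\big)\le C_R\sum_{t\ge1}t^{-3/2}<\infty .
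\]
So $\pi_I(\Lc)$ has zero $s$-dimensional content, and its dimension is at most $s$.
\end{proof}

\section{The limit set}\label{sec:limit}

\subsection{Support and fibres}

\begin{lem}\label{lem:support}
Almost surely, every weak limit of harmonic measures $\omega_{Z_{u_j}(t_j)}$ with $t_j\to\infty$ is supported on $\supp\mu_\infty$. Moreover, $\Lc\subseteq\Lambda=\supp\mu_\infty$.
\end{lem}

\begin{proof}
The motion is independent of the genealogy. So the empirical limit measure of the descendants of a particle at $z$ has mean $\omega_z$, the exit law of Brownian motion from $z$. Hence, for open $U\subseteq F$,
\[
\PP(\mu_\infty(U)>0\mid\cF_t)\ge\max_{u\in\cN(t)}\omega_{Z_u(t)}(U).
\]
By L\'evy's zero--one law, the right-hand side tends to zero on $\{\mu_\infty(U)=0\}$. Applying this to a countable base of open sets proves the first claim, and shows that $\Lambda\subseteq\supp\mu_\infty$. The reverse inclusion holds because $\mu_\infty$ is carried by limits of rays and $\Lambda$ is closed.

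Finally, $\exp(\fa^+)$ maps each ball around the origin of the chart into itself. So if $z_j$ stays at bounded distance from $k\exp(\fa^+)o$, then $\inf_j\omega_{z_j}(U)>0$ for every neighbourhood $U$ of $kP$. This gives $\Lc\subseteq\supp\mu_\infty$.
\end{proof}

Let $E\subseteq F$ be a random closed set determined by the process. Call $E$ \emph{hereditary} if, for each $t$, almost surely $E\supseteq g_u(t)E_u$ for all $u\in\cN(t)$. Here $E_u$ is the copy of $E$ determined by the descendants of $u$, translated by $g_u(t)^{-1}$. The sets $\Lambda$ and $\supp\mu^v$ are hereditary.

\begin{lem}\label{lem:hereditary}
Let $s$ be an element of the Weyl group, and let $E$ be a hereditary set that almost surely meets $NsP$. Then almost surely, for all $n\in N$,
\[
nP\in\Lambda\quad\Longrightarrow\quad nsP\in E .
\]
In particular, $\supp\mu^v=\Lambda$ almost surely for each $v\in\cV$.
\end{lem}

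\begin{proof}
For $U$ in a countable base of open sets, let $p_U(g)=\PP(gE\cap U\ne\emptyset)$. Then
\[
\PP(E\cap U\ne\emptyset\mid\cF_t)\ge\max_{u\in\cN(t)}p_U(g_u(t)).
\]
So on $\{E\cap U=\emptyset\}$, the maximum tends to zero along the integers.

Consider a ray with $n_t\to n$ and $H_t/t\to\rho$. For each $n'\in N$,
\[
g_tn'sP=n_t(e^{H_t}n'e^{-H_t})sP\longrightarrow nsP .
\]
Hence $p_U(g_t)\to1$ whenever $nsP\in U$. It follows that $E$ meets every such $U$, and so $nsP\in E$. The limits $nP$ of such rays carry $\mu_\infty$, so they are dense in $\Lambda$. The implication follows because $E$ is closed.

For the last claim, take $E=\supp\mu^v$ and $s$ the identity. The inclusion $\supp\mu^v\subseteq\Lambda$ is clear.
\end{proof}

\begin{prop}\label{prop:fibres}
If $\beta>\beta_\alpha$, then almost surely $\Lambda$ is a union of fibres of $\pi_{\{\alpha\}}$.
\end{prop}

\begin{proof}
The projection of $\rho$ on the wall $\{\alpha=0\}$ is $(\rho+s_\alpha\rho)/2$. Its distance from $\rho$ is $\sqrt{2\beta_\alpha}<\sqrt{2\beta}$. Moving slightly further towards $s_\alpha\rho$, we find $v\in s_\alpha\fa^{++}$ with $\theta(v)>0$. The measure $M^v$ is almost surely non-zero. By Lemma \ref{lem:outside} and \eqref{eq:one}, $\Lambda$ almost surely meets $Ns_\alpha P$.

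We apply Lemma \ref{lem:hereditary} with $E=\Lambda$. Since the law of $\Lambda$ is $K$-invariant, the following holds almost surely for all $k$ in a fixed countable dense subset of $K$ and all $n\in N$:
\begin{equation}\label{eq:flip}
knP\in\Lambda\quad\Longrightarrow\quad kns_\alpha P\in\Lambda .
\end{equation}

Let $\xi\in\Lambda$, and let $\xi'\ne\xi$ lie in the same fibre. As $P_{\{\alpha\}}=P\cup Ps_\alpha P$, there is $g\in G$ with $\xi=gP$ and $\xi'=gs_\alpha P$. Since $G=KNA$, we may take $g=kn$. Choose $k_j\to k$ in the countable set. For large $j$ we have $\xi=k_jn_jP$ with $n_j\to n$, because the chart is open. By \eqref{eq:flip}, the points $k_jn_js_\alpha P$ lie in $\Lambda$. They converge to $\xi'$.
\end{proof}

\subsection{The remaining directions}

In this subsection $I=\{\alpha:\beta>\beta_\alpha\}$, and we assume that $I\ne\Pi$. Put $\delta=\max_{\alpha\notin I}\delta_\alpha(\beta)$. Write $z=xlo$ with $x\in N_I$ and $l\in N^IA$. We have to control the coordinate $x$ along every ray, including the rays along which $l$ backtracks. The following lemma reduces this to a problem on the real line.

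\begin{lem}\label{lem:heights}
There are finitely many functions $b_j(z)=\alpha_j(H(k_jz))$, with $\alpha_j\notin I$ and $k_j\in K$, such that $b=\min_jb_j$ satisfies
\[
\|\Ad(l)|_{\fn_I}\|\le Ce^{-b(z)}\qquad\text{whenever }b(z)\ge0 .
\]
\end{lem}

\begin{proof}
For $\alpha\notin I$, let $V_\alpha$ be the sum of the spaces $\fg_{-\gamma}$ with $\gamma-\alpha$ in the span of $I$. It is $L_I$-invariant. The Lie algebra $\fn$ is generated by the spaces $\fg_{-\alpha}$, $\alpha\in\Pi$. Therefore $V_\alpha$ is generated by $\fg_{-\alpha}$ as an $L_I$-module, and the $V_\alpha$ generate $\fn_I$ as a Lie algebra. As $b(z)\ge0$, it suffices to prove the bound on each $V_\alpha$.

Let $p:V_\alpha\to\fg_{-\alpha}$ be the orthogonal projection. For $m\in N^I$ we have $p\Ad(me^H)=e^{-\alpha(H)}p$. Let $K_I=K\cap L_I$. Since $L_I=N^IAK_I$ and $K_I$ normalises $N_I$, we obtain
\[
\|p\Ad(k)\Ad(l)\|=e^{-\alpha(H(klo))}=e^{-\alpha(H(kz))}\qquad(k\in K_I).
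\]

A vector killed by all the maps $p\Ad(k)$, $k\in K_I$, is killed by $p\Ad(l')$ for all $l'\in L_I$. As $\Ad(L_I)$ is closed under transposition, this vector is orthogonal to the module generated by $\fg_{-\alpha}$, so it is zero. Hence finitely many of the maps $p\Ad(k)$ already have trivial common kernel. For these $k$ we get $\|\Ad(l)|_{V_\alpha}\|\le C\max_k\|p\Ad(k)\Ad(l)\|$.
\end{proof}

Let $k$ now denote an integer. A \emph{$k$-visit} is a triple $(j,u,t)$, with $t\ge0$ an integer and $u\in\cN(t+1)$, such that $b_j(Z_u(t))\in[k,k+1)$. Recall that $\Delta(u,t)$ is the maximal displacement of $u$ during $[t,t+1]$.

\begin{lem}\label{lem:visits}
Almost surely, $b$ is bounded below on the set of all particle positions, and there are finitely many $k$-visits for each $k$. Moreover, for all large $k$:
\begin{enumerate}
\item[(i)] there are at most $Ck^3e^{\delta k}$ $k$-visits;
\item[(ii)] at most $Ck^3$ of them lie on any one ray;
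\item[(iii)] each of them has $\Delta(u,t)\le k^{2/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat one index $j$, and write $\alpha=\alpha_j$ and $\delta_\alpha=\delta_\alpha(\beta)$. By $K$-invariance, $Y_u(t)=b_j(Z_u(t))$ is a BBM on $\RR$ with variance $|\alpha|^2$ and drift $\langle\rho,\alpha\rangle$. We have
\begin{equation}\label{eq:quadratic}
\beta-\delta_\alpha\langle\rho,\alpha\rangle+\tfrac12\delta_\alpha^2|\alpha|^2=0 .
\end{equation}
So $\sum_ue^{-\delta_\alpha Y_u(t)}$ is a non-negative martingale. It is almost surely bounded, and therefore the $Y_u(t)$ are bounded below. It thus suffices to fix $L$ and count the visits whose path has stayed above $-L$ up to time $t$.

By the many-to-one formula and Girsanov's theorem,
\[
\EE\sum_{u\in\cN(t)}f(Y_u(s),s\le t)=\widetilde\EE\big[e^{\delta_\alpha Y_t}f(Y_s,s\le t)\big].
\]
On the right, $Y$ is a Brownian motion with drift $\langle\rho,\alpha\rangle-\delta_\alpha|\alpha|^2\ge0$. Kill it at $-L$. Starting from $[k,k+1)$, it has probability at least $c_L/(1+|k|)$ of never being in this interval at a later integer time. For zero drift this is the gambler's ruin estimate. For positive drift the probability is bounded below.

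Consequently, the expected number of $k$-visits that are preceded by at least $i$ others on the same line of descent is at most
\[
C_L(1+|k|)\,e^{\delta_\alpha k}\,e^{-c_Li/(1+|k|)} .
\]
Taking $i=0$ gives finiteness, and gives (i) by Markov's inequality and Borel--Cantelli. Taking $i=k^3$ gives (ii). The displacement after time $t$ is independent of the past. So the expected number of $k$-visits violating (iii) is at most $C_Lke^{\delta_\alpha k-ck^{4/3}}$, which is summable.
\end{proof}

\begin{prop}\label{prop:upper}
Almost surely, $\dim\pi_I(\Lambda)\le\delta$.
\end{prop}

\begin{proof}
Along a line of descent, write $g_t=x_tl_t$. An increment $x'l'$ made after time $t$ multiplies $x_t$ on the right by $l_tx'l_t^{-1}$. Suppose that $t$ is an integer and that $k=\lfloor b(Z_t)\rfloor$ is large. Then a $k$-visit occurs at time $t$. By \eqref{eq:sizes} and Lemmas \ref{lem:heights} and \ref{lem:visits}(iii), for all $t'\in[t,t+1]$,
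\begin{equation}\label{eq:step}
d_N(x_t,x_{t'})+\|\Ad(l_{t'})|_{\fn_I}\|\le e^{-k+Ck^{2/3}} .
\end{equation}

Fix a large integer $q$. Let $S_q$ be the set of the points $x_u(t+1)$, over all $k$-visits $(j,u,t)$ with $k<q$. By Lemma \ref{lem:visits}, $|S_q|\le e^{\delta q+o(q)}$, and all these visits are completed by some finite time $T_q$.

Take any particle alive after $T_q$. Let $t$ be the last integer time at which its ancestor had $b<q$; it exists because $b(o)=0$. The ancestor at time $t+1$ has its $x$-coordinate in $S_q$. By \eqref{eq:step} and Lemma \ref{lem:visits}(ii), the $x$-coordinate has since moved by at most
\[
r_q=\sum_{k\ge q}Ck^3e^{-k+Ck^{2/3}}=e^{-q+o(q)} .
\]

Now let $z_i=x_il_io$ be particle positions converging to $\xi\in\Lambda$. Their times tend to infinity. So $x_i$ is eventually within distance $r_q$ of $S_q$, and $\Ad(l_i)|_{\fn_I}\to0$ by \eqref{eq:step}. Along a subsequence $x_i\to x$, and then $\pi_I\omega_{z_i}\to\delta_{xP_I}$. Thus $\pi_I(\xi)=xP_I$. We conclude that $\pi_I(\Lambda)$ is a bounded subset of the chart which is covered by $e^{\delta q+o(q)}$ balls of radius $e^{-q+o(q)}$.
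\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The identity $\Lambda=\supp\mu_\infty$ is in Lemma \ref{lem:support}. Part (i) follows from Proposition \ref{prop:fibres}, because $P_I$ is generated by $P$ and the groups $P_{\{\alpha\}}$, $\alpha\in I$. Since $\pi_I$ is a smooth locally trivial fibration, it follows that
\[
\dim\Lambda=\dim(P_I/P)+\dim\pi_I(\Lambda).
\]
So Proposition \ref{prop:upper} gives the first inequality in (ii). For the second, recall that $\langle\rho,\alpha\rangle=(\frac12m_\alpha+m_{2\alpha})|\alpha|^2$. Hence, for $\alpha\notin I$,
\begin{equation}\label{eq:deltabound}
\delta_\alpha\le\tfrac12m_\alpha+m_{2\alpha}<m_\alpha+m_{2\alpha}\le\dim F_I .
\end{equation}

For the lower bound, let $\alpha\notin I$ and $v=\rho-y\alpha$ with $0\le y<\delta_\alpha$. Distinct simple roots have non-positive inner product, so \eqref{eq:quadratic} shows that $v\in\cV$. It also shows that
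\[
\frac{\theta(v)}{\alpha(v)}=\frac{\beta-y^2|\alpha|^2/2}{\langle\rho,\alpha\rangle-y|\alpha|^2}\longrightarrow\delta_\alpha\qquad(y\uparrow\delta_\alpha).
\]
This includes the case $\beta=\beta_\alpha$, where the quotient equals $(\delta_\alpha+y)/2$. We have $\varphi_s(v)\le s\alpha(v)$ for $s\le m_\alpha$, so $D_I(v)\ge m_\alpha\wedge(\theta(v)/\alpha(v))$. Theorem \ref{thm:measure} now gives $\dim\pi_I(\Lambda)\ge m_\alpha\wedge\delta_\alpha$.

By \eqref{eq:deltabound}, $\delta_\alpha\le m_\alpha$ whenever $2m_{2\alpha}\le m_\alpha$. By the classification of real simple Lie algebras, this last inequality fails only for $(m_\alpha,m_{2\alpha})=(4,3)$ and $(8,7)$. These occur only in $Sp(p,p+1)$ and $F_{4(-20)}$ respectively. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Let $v\in\cV$. By Lemma \ref{lem:inside}, $M^v$-almost every ray satisfies $d(Z_t,n_\infty e^{tv}o)=o(t)$. So it converges to $k(v/|v|)(\infty)$, where $kP=n_\infty P$. These flags are dense in $\Lambda$ by Lemma \ref{lem:hereditary}. Letting $v$ range over a countable dense subset of $\cV$ and taking the closure gives one inclusion.

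Conversely, let $z_j=k_je^{H_j}o$ be particle positions with $H_j\in\fa^+$, $|H_j|\to\infty$, $H_j/|H_j|\to v$ and $k_j\to k$. We first check that $v\in\mathcal C$. If $\beta\ge\beta_c$, then $\mathcal C$ contains all unit vectors of $\fa^+$. Suppose that $\beta<\beta_c$, and let $\eta>0$. By \eqref{eq:heat} and Borel--Cantelli, for large integers $t$ all particles satisfy
\[
|\kappa(Z_u(t))/t-\rho|\le\sqrt{2\beta}+\eta,\qquad\Delta(u,t)\le t^{2/3}.
\]
The set $\{v'\in\fa^+:|v'-\rho|\le\sqrt{2\beta}\}$ is the closure of $\cV$ and does not contain $0$. Hence $v\in\mathcal C$.

Let $J=\{\alpha\in\Pi:\alpha(v)=0\}$. Then $e^{H_j}$ contracts the chart of $F_J$ to the origin, so every weak limit of $\omega_{z_j}$ is supported on $kP_J/P$. By Lemma \ref{lem:support}, $\Lambda$ contains a flag $k'P$ with $k'\in K\cap kP_J$. Since $P_J$ fixes $v(\infty)$, the limit of $z_j$ is $kv(\infty)=k'v(\infty)$.
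\end{proof}

\section{Hyperbolic groups}\label{sec:group}

Let $(X_k)$ be the $\nu$-random walk on $\Gamma$, let $\xi\in\partial\Gamma$ be its limit and let $\eta$ be the law of $\xi$. Write $(\cdot|\cdot)$ for the Gromov product and $B(\zeta,q)=\{\zeta':(\zeta|\zeta')\ge q\}$. This set is comparable to a visual ball of radius $a^{-q}$. We use Tanaka's theorem \cite[Theorem 1.1]{Tan}:
\begin{equation}\label{eq:tanaka}
\lim_{q\to\infty}-\frac1q\log\eta(B(\zeta,q))=\frac h\ell\qquad\text{for $\eta$-almost every }\zeta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:group}]
Define a measure $M$ by giving the rays through a particle $u$ the mass
\[
\lim_{k\to\infty}e^{-\beta k}\#\{\text{descendants of $u$ in generation }k\}.
\]
Under $\EE M$, the path of a ray is the $\nu$-random walk. As in Proposition \ref{prop:conv}, $\mu_\infty$ is the normalised image of $M$ under the limit map. The sum of the squared masses in generation $k$ has mean $O(e^{-\beta k})$, so $M$ has no atoms. The many-to-two formula reads
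\begin{equation}\label{eq:twogroup}
\EE\iint f\,dM\,dM=C\sum_{k\ge0}e^{-\beta k}\,\EE^k[f],
\end{equation}
where under $\PP^k$ two walks coincide until time $k$ and then continue independently.

\emph{Upper bound.} By \eqref{eq:tanaka}, $\eta$ is carried by a deterministic set of dimension $h/(\ell\log a)$. The image of $\EE M$ is $\eta$, so this set almost surely carries $\mu_\infty$.

Next, the steps are bounded and $|X_k|/k\to\ell>0$. Hence $(X_k|X_{k+1})=\ell k+o(k)$, and summing visual distances gives $(X_k|\xi)\ge\ell k-o(k)$. So for $\eps>0$, the limit of $M$-almost every ray lies, for all large $k$, in one of the sets $\{\zeta:(X_u|\zeta)\ge(\ell-\eps)k\}$, with $u$ in generation $k$. There are $O(e^{\beta k})$ such sets, each of diameter at most $Ca^{-(\ell-\eps)k}$. Letting $\eps\to0$ shows that $\mu_\infty$ is carried by a set of dimension at most $\beta/(\ell\log a)$.

\emph{Lower bound.} Fix $0<s<(\beta\wedge h)/\ell$, and $\eps>0$ with $s\ell<\beta-\eps$. By \eqref{eq:tanaka}, for large $C_1$ the set
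\[
E=\{\zeta:\eta(B(\zeta,q))\le C_1e^{-sq}\text{ for all }q\in\RR\}
\]
has positive $\eta$-measure. The sequence $X_k^{-1}\xi$ is stationary and ergodic, with marginal $\eta$. So the first $k'\ge k$ with $X_{k'}^{-1}\xi\in E$ satisfies $k'-k=o(k)$. The measure $\eta$ is stationary and $\supp\nu$ generates $\Gamma$ as a semigroup, so $X_k\eta\le C^{k'-k}X_{k'}\eta$. Therefore, uniformly in $q$,
\[
(X_k\eta)(B(\xi,q))\le C^{k'-k}\,\eta\big(B(X_{k'}^{-1}\xi,\,q-|X_{k'}|)\big)\le C_1e^{s\ell k+o(k)}e^{-sq}.
\]

Let $\cT(R)$ be the set of rays with $(X_k\eta)(B(\xi,q))\le Re^{(\beta-\eps)k-sq}$ for all $k$ and $q$. We have just shown that these sets exhaust $M$ as $R\to\infty$. Under $\PP^k$, given the first walk, the limit of the second has law $X_k\eta$. So \eqref{eq:twogroup} gives
\[
\EE\,(M\otimes M)\{(u,u'):u\in\cT(R),\ (\xi_u|\xi_{u'})\ge q\}\le CR\,e^{-sq}\sum_{k\ge0}e^{-\eps k}.
\]
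The image of $M|_{\cT(R)}$ thus has finite energy in every dimension below $s/\log a$. We let $R\to\infty$ and $s\uparrow(\beta\wedge h)/\ell$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{quest}
For groups with a factor $Sp(p,p+1)$ or $F_{4(-20)}$, our bounds on $\dim\Lambda$ can differ when $\delta_\alpha(\beta)>m_\alpha$. Is $\dim\pi_I(\Lambda)=\sup_{v\in\cV}D_I(v)$, with $I=\{\alpha:\beta>\beta_\alpha\}$, in these cases too? For all other groups this follows from the proof of Theorem \ref{thm:limit}.
\end{quest}

\begin{quest}
Consider a branching random walk on a lattice of higher rank, with a finitely supported symmetric step distribution that generates the lattice. Is there always a range of offspring means for which the process leaves every finite set and has the whole Furstenberg boundary as its limit set? Our proof of Proposition \ref{prop:fibres} uses invariance under $K$, which is not available there.
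\end{quest}

\begin{quest}
What is the dimension of $\mu_\infty$ for a branching random walk on $G$ with an arbitrary finitely supported Zariski dense step distribution? Theorems \ref{thm:measure} and \ref{thm:group} suggest formula \eqref{eq:D}, with $\beta$ as the growth rate, the Lyapunov vector as the velocity, and the partial dimensions of the stationary measure in place of the root multiplicities.
\end{quest}

\end{document}
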